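\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Leb}{Leb}
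\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\lct}{lct}

\title{The best exponent in the equidistribution and counting of periodic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a torsion-free cocompact lattice in a simple Lie group $G$ of real rank at least two. Dang and Li showed that the periodic tori with a regular period of length less than $T$ equidistribute with error $e^{-uT}$, for some $u>0$. We find the largest possible $u$ for all but finitely many Lie algebras, including $\mathfrak{sl}(n,\R)$ for every $n\geq 6$. It is independent of $\Gamma$ and is dictated by a second main term. When this term is included, we determine the best exponent for every $G$ up to an absolute multiplicative constant.
\end{abstract}

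\section{Introduction}

Let $G$ be a connected real linear Lie group whose Lie algebra $\fg$ is simple, of real rank $r\geq2$. Fix an Iwasawa decomposition $G=KAN$, set $M:=Z_K(A)$, and let $\Gamma<G$ be a torsion-free cocompact lattice. The group $A$ acts on the right on the space of Weyl chambers $\Gamma\backslash G/M$. We ask how fast its compact orbits equidistribute.

\subsection{Error terms on hyperbolic surfaces}

The model for this question is a compact hyperbolic surface. Huber \cite{Hu} counted its closed geodesics, and Margulis \cite{Ma} and Bowen \cite{Bo} proved that they equidistribute. Hejhal \cite{He} and Randol \cite{Ra} expanded the counting function up to an error $O(e^{3T/4})$, with one secondary term for each small eigenvalue of the Laplacian. The best exponent therefore depends on the surface, and in general it is unknown. We shall see that in higher rank it can usually be computed from the root system.

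\subsection{Main results}

Let $\fa$ be the Lie algebra of $A$, with the norm given by the Killing form. Let $\fa^+$ be the closed positive chamber and $\fa^{++}$ its interior. We write $\Sigma^+$ and $\Pi$ for the positive and the simple restricted roots, $m_\alpha:=\dim\fg_\alpha$, and $2\rho:=\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$.

\begin{defin}
A \emph{periodic torus} is a compact $A$-orbit $F\subset\Gamma\backslash G/M$. It identifies with $\fa/\Lambda(F)$ for a lattice $\Lambda(F)$, whose elements are the \emph{periods} of $F$. Lebesgue measure on $\fa$ induces a measure $L_F$ on $F$, of mass $\vol_\fa(F)$. For a bounded set $\Omega\subset\fa$ we put
\[\mu_\Omega:=\sum_F|\Lambda(F)\cap\Omega\cap\fa^{++}|\;L_F,\]
and we write $\mu_T$ when $\Omega=B^{++}_\fa(0,T):=B_\fa(0,T)\cap\fa^{++}$.
\end{defin}

Let $m_\Gamma$ be the Haar probability measure, $D_T:=K\exp(B_\fa(0,T))K$, and $|f|_{Lip}$ the sum of $\|f\|_\infty$ and the Lipschitz constant of $f$. The main theorem of Dang and Li \cite{DL} gives constants $C_G>0$ and $u>0$ such that, for all Lipschitz functions $f$,
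\begin{equation}\label{eq:DL}
\frac{\mu_T(f)}{\vol(D_T)}=C_G\,m_\Gamma(f)+O\big(e^{-uT}|f|_{Lip}\big).
\end{equation}
Here $\vol(D_T)\asymp T^{(r-1)/2}e^{\delta_0T}$ with $\delta_0:=\|2\rho\|$. We introduce a second exponent
\[\delta_1:=\max_{\alpha\in\Pi}\big\|2\rho-\min(m_\alpha,2)\,\alpha\big\|<\delta_0\]
and a different main term, in which $\mathrm dm$ is the Haar probability measure of $M$:
\[V(T):=\int_{B^{++}_\fa(0,T)}J(Y)\dd Y,\qquad
J(Y):=e^{2\rho(Y)}\int_M\prod_{\alpha\in\Sigma^+}\det\big(1-e^{-\alpha(Y)}\Ad(m)|_{\fg_\alpha}\big)^2\dd m .\]

\paragraph{Main counting result}

\begin{theorem}\label{thm:count}
The following holds for all $G$, apart from those with Lie algebra in a finite set of isomorphism classes. In particular it holds for the split groups of types $A_r,D_r$ $(r\geq5)$, $B_r,C_r$ $(r\geq3)$, $F_4,E_6,E_7,E_8$. There exist $\eta>0$ and $b\in\{\frac{r-2}2,\frac{r-1}2\}$, depending only on $G$, such that for every $\Gamma$, as $T\to\infty$,
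\[\sum_F|\Lambda(F)\cap B_\fa^{++}(0,T)|\vol_\fa(F)=V(T)+O\big(e^{(\delta_1-\eta)T}\big)
\quad\text{and}\quad
\big|V(T)-C_G\vol(D_T)\big|\asymp T^be^{\delta_1T}.\]
\end{theorem}

\paragraph{Main equidistribution results}
The counting formula is the case $f=1$ of the next statement.

\begin{theorem}\label{thm:equi}
For $G$ and $\eta$ as in Theorem \ref{thm:count}, every $\Gamma$, all $T\geq1$ and all Lipschitz $f$,
\[\mu_T(f)=V(T)\,m_\Gamma(f)+O\big(e^{(\delta_1-\eta)T}|f|_{Lip}\big).\]
Consequently, \eqref{eq:DL} holds if and only if $u\leq\delta_0-\delta_1$.
\end{theorem}

With $V(T)$ as normalisation one can go much further, and no group has to be excluded.

\begin{theorem}\label{thm:rate}
There is an absolute constant $c>0$ such that the following holds for every $G$ and $\Gamma$.
\begin{itemize}
\item[(i)] With $u=c\,\delta_0/\dim N$, for all $T\geq1$ and all Lipschitz $f$,
\[\frac{\mu_T(f)}{V(T)}=m_\Gamma(f)+O\big(e^{-uT}|f|_{Lip}\big).\]
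\item[(ii)] This fails for every $u>\frac12\delta_0/\dim N$, even if $V$ is replaced by any other positive function.
\end{itemize}
\end{theorem}

For example, for $\SL(n,\R)$ with $n\geq6$, the best exponent in \eqref{eq:DL} is
\[\sqrt{\frac{n^2-1}6}-\sqrt{\frac{n^2-1}6-\frac1n},\]
which has order $n^{-2}$. The best exponent for the normalisation $V(T)$ has order $n^{-1}$.

Dang and Li also treat parallelotopes $\cP=\{Y:0\leq\alpha(Y)\leq a_\alpha\text{ for all }\alpha\in\Pi\}$, where $a_\alpha>0$. They obtain the main term $C_G'e^{\delta_\cP T}$, with $\delta_\cP:=\max_\cP2\rho$, and a relative error $e^{-u_\cP T}$ for some $u_\cP>0$.

\begin{theorem}\label{thm:para}
Let $G=\SL(n,\R)$ with $n\geq90$, and write $2\rho=\sum_{\alpha\in\Pi}n_\alpha\alpha$. For every $\Gamma$ and every $\cP$, with $a_{\min}:=\min_\alpha a_\alpha$, we have for all $T\geq1$ and all Lipschitz $f$
\[e^{-\delta_\cP T}\mu_{T\cP}(f)=C_G'\Big(1+\sum_{\alpha\in\Pi}\frac{n_\alpha}{n_\alpha-2}\,e^{-2a_\alpha T}\Big)m_\Gamma(f)+O_\cP\big(e^{-2.05\,a_{\min}T}|f|_{Lip}\big).\]
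In particular the best value of $u_\cP$ is $2a_{\min}$.
\end{theorem}

The exponential growth rate $\delta_0$ of periodic tori goes back to Spatzier \cite{Sp}. Deitmar \cite{De} found the leading term of the count for parallelotopes. Guedes Bonthonneau, Guillarmou and Weich \cite{GGW} proved an equidistribution formula for Anosov actions, with periods in a cone that avoids the walls. Their weight is the inverse of the determinant that we average to form $J$. The exponential error term is due to Dang and Li, whose exponent comes from a spectral gap through the lattice point counting of Gorodnik and Nevo. For some non-cocompact lattices, see \cite{DGS,DL0}. We know of no earlier determination of the best exponent in higher rank.

\begin{rem}
We do not determine the best exponent in \eqref{eq:DL} for the finitely many remaining Lie algebras, which include $\mathfrak{sl}(n,\R)$ for $n=3,4,5$. Our constant $c$ is very small, and the exact exponent in Theorem \ref{thm:rate} remains open. Formula \eqref{eq:DL} also holds in rank one and for irreducible lattices in products, which we do not consider.
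\end{rem}

\subsection{Overview of the proofs}

We cut the element $e^Y$ into $p$ equal steps and insert random perturbations between them. These have unit size in the root directions that one step contracts below a small scale $\eps$. The product then stays in $B_{C\eps}e^YB_{C\eps}$, where $B_t\subset G$ is the ball of radius $t$. By a closing lemma, which has to remain valid at distance of order $\eps$ from the walls, the trace of the resulting operator computes $\mu_\Omega(f)$ with relative error about $\eps$. The same trace is estimated by H\"older's inequality. Each step contributes a small operator norm, by Oh's bounds \cite{Oh}, and each perturbation contributes a Schatten $p$-norm.

The choice $p=2$ gives Theorems \ref{thm:count}, \ref{thm:equi} and \ref{thm:para}. For Theorem \ref{thm:rate} we show that, for an absolute value of $p$, the Schatten norms cost only an absolute power of $\eps$.

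Closing lemmas have been used for counting since Margulis \cite{Ma}; see \cite{CF} for regular directions in higher rank. The idea of bounding singularities of word maps independently of the rank by degeneration is due to Aizenbud and Avni \cite{AA}; see also \cite{GH,AGL}. The degeneration of matrix multiplication that we use is Strassen's \cite{St}.

\subsection*{Organization of the paper}
Section \ref{sec:back} collects standard facts. Section \ref{sec:trace} contains the trace estimate, Section \ref{sec:thin} an upper bound for periods in thin sets, and Section \ref{sec:closing} the closing lemma. They are combined into a local equidistribution theorem in Section \ref{sec:local}. Theorems \ref{thm:count}, \ref{thm:equi} and \ref{thm:para} are proved in Section \ref{sec:best}, and Theorem \ref{thm:rate} in Section \ref{sec:rate}.

\paragraph{Notation.} The letter $C$ and the constants in $\ll$, $\asymp$, $O(\cdot)$ may depend on $G$, $\Gamma$ and $p$, and $C$ may change from line to line. An \emph{absolute} constant depends on none of these.

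\section{Background}\label{sec:back}

\begin{center}
\fbox{\begin{minipage}{.75\textwidth}
Throughout, $G$ is connected, linear and simple of real rank $r\geq2$, and $\Gamma$ is a torsion-free cocompact lattice.
\end{minipage}}
\end{center}

\paragraph{Roots}
Let $\fm$ and $\fn$ be the Lie algebras of $M$ and $N$, and let $N^-=\exp\fn^-$ be opposite to $N$. We identify $\fa$ with its dual. Applying the reflection in $\alpha$ to the sum defining $2\rho$ gives
\begin{equation}\label{eq:rho}
\langle2\rho,\alpha\rangle\geq m_\alpha\|\alpha\|^2\quad(\alpha\in\Sigma^+),\qquad
\langle2\rho,\alpha\rangle=(m_\alpha+2m_{2\alpha})\|\alpha\|^2\quad(\alpha\in\Pi).
\end{equation}
For $0\neq X\in\fg_\alpha$, the representation theory of $\mathfrak{sl}_2$ shows that $\operatorname{ad}X$ maps $\fm\oplus\fa$ onto $\fg_\alpha$ and $\fg_\alpha$ onto $\fg_{2\alpha}$. Hence
\begin{equation}\label{eq:mult}
\fg_\alpha^M\neq0\ \Longrightarrow\ m_\alpha=1\ \Longrightarrow\ m_{2\alpha}=0.
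\end{equation}
A \emph{strongly orthogonal system} is a set $\cO\subset\Sigma^+$, possibly empty, such that neither $\gamma+\gamma'$ nor $\gamma-\gamma'$ is a root for any $\gamma,\gamma'\in\cO$, equal or not.

\paragraph{Small balls}
We use the left invariant, right $K$-invariant metric $d$ on $G$ given by the Killing form and the Cartan involution. Let $B_t$ be the closed ball of radius $t$ around $e$. Conjugation by an element of a fixed compact set sends $B_t$ into $B_{Ct}$. A measure on $G$ is called \emph{$M$-invariant} if it is invariant under conjugation by $M$. For $0<t\leq1$ we fix a smooth $M$-invariant probability density $\theta_t$ supported in $B_t$, with $\theta_t\ll t^{-\dim G}$ everywhere and $\theta_t\gg t^{-\dim G}$ on $B_{t/2}$.

\paragraph{Kernels}
Let $\pi$ be the right regular representation on $L^2(\Gamma\backslash G)$, and $L^2_0$ the orthogonal complement of the constants. For $\Psi\in C_c^\infty(G)$, the operator $\pi(\Psi)$ is of trace class, with kernel $\sum_{\gamma\in\Gamma}\Psi(x^{-1}\gamma y)$. A function $f$ on $\Gamma\backslash G/M$ acts by multiplication, and
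\begin{equation}\label{eq:trace}
\tr\big(f\pi(\Psi)\big)=\sum_{[\gamma]}\int_{\Gamma_\gamma\backslash G}f(x)\Psi(x^{-1}\gamma x)\dd x,
\end{equation}
where $[\gamma]$ runs over the conjugacy classes of $\Gamma$ and $\Gamma_\gamma$ is the centralizer.

For even $p$, the Schatten norm is given by $\|Q\|_p^p=\tr(QQ^*)^{p/2}$, which is an integral of a product of kernels. So $\|Q\|_p\leq\|Q'\|_p$ whenever the kernel of $Q'$ dominates the modulus of the kernel of $Q$. We call this the \emph{majorant property}.

\paragraph{Loxodromic elements}
For $l=e^Zm\in AM$ we write $\log l:=Z$ and $\mathrm dl:=\mathrm dZ\dd m$. An element of $G$ is \emph{loxodromic} if it equals $yly^{-1}$ with $l\in A^{++}M$. These elements form an open set diffeomorphic to $G\times_{AM}A^{++}M$; in particular the coset $yAM$ is unique. For $l=e^Zm\in A^{++}M$ put
\[D(l):=\big|\det(1-\Ad(l)|_{\fn\oplus\fn^-})\big|=e^{2\rho(Z)}\prod_{\alpha\in\Sigma^+}\det\big(1-e^{-\alpha(Z)}\Ad(m)|_{\fg_\alpha}\big)^2,\]
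\[\Orb_l(\Psi):=\int_{G/AM}\int_M\Psi(ymlm^{-1}y^{-1})\dd m\dd y .\]
Thus $J(Z)=\int_MD(e^Zm)\dd m$. Suppose that $\Psi\in C_c^\infty(G)$ is supported in the loxodromic set. Then $\Orb_l(\Psi)$ is continuous in $l$, and for every continuous class function $h$ on this set, Weyl's integration formula reads
\begin{equation}\label{eq:weyl}
\int_Gh\Psi=\int_{A^{++}M}h(l)D(l)\Orb_l(\Psi)\dd l .
\end{equation}

For loxodromic $\gamma\in\Gamma$, write $\gamma=g_\gamma l_\gamma g_\gamma^{-1}$ with $l_\gamma\in A^{++}M$, and set $F_\gamma:=\Gamma g_\gamma AM$. By a lemma of Selberg, $F_\gamma$ is a periodic torus. The map $[\gamma]\mapsto(\log l_\gamma,F_\gamma)$ is a bijection from the loxodromic classes onto the pairs $(Y,F)$ with $Y\in\Lambda(F)\cap\fa^{++}$. Both facts are in \cite{DL}, in the section on conjugacy classes and periodic tori. Therefore
\[\mu_\Omega=\sum_{[\gamma]\text{ loxodromic},\ \log l_\gamma\in\Omega}L_{F_\gamma}.\]

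\begin{lem}\label{lem:geom}
Let $\Psi\geq0$. The term of a loxodromic class $[\gamma]$ in \eqref{eq:trace} equals $\Orb_{l_\gamma}(\Psi)\vol_\fa(F_\gamma)$ when $f=1$. If $\Psi(yl_\gamma y^{-1})\neq0$ implies $y\in B_tAM$, then for Lipschitz $f$ it equals
\[\Orb_{l_\gamma}(\Psi)\big(L_{F_\gamma}(f)+O(t\,|f|_{Lip}\vol_\fa(F_\gamma))\big).\]
\end{lem}
\begin{proof}
The group $\Gamma':=g_\gamma^{-1}\Gamma g_\gamma\cap AM$ is discrete and torsion-free, so $\log$ maps it isomorphically onto $\Lambda(F_\gamma)$. It is thus abelian. As the centralizer of $l_\gamma$ lies in $AM$, we get $\Gamma'=g_\gamma^{-1}\Gamma_\gamma g_\gamma$. Writing $x=g_\gamma ly^{-1}$, the term becomes
\[\int_{G/AM}\int_{\Gamma'\backslash AM}f(g_\gamma ly^{-1})\,\Psi(yl^{-1}l_\gamma ly^{-1})\dd l\dd y.\]
A fundamental domain for $\Gamma'$ is $\exp(\mathcal F)M$, where $\mathcal F$ is one for $\Lambda(F_\gamma)$. This gives the first claim. For the second, choose the representatives $y$ in $B_t$, replace $f(g_\gamma ly^{-1})$ by $f(g_\gamma l)$, and use that $f$ is right $M$-invariant.
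\end{proof}

\section{An effective trace estimate}\label{sec:trace}

In Sections \ref{sec:trace}--\ref{sec:local} we fix an even integer $p\geq2$, a vector $Y\in\fa^+$, a number $s\geq0$ and a strongly orthogonal system $\cO$. We set
\[a:=e^{Y/p},\qquad\eps:=\eps_0e^{-s},\]
where $\eps_0>0$ is a sufficiently small constant. All estimates are uniform in $Y$ and $s$.

\subsection{The norm of one step}

We use two published results. Oh's theorem \cite[Theorem 1.1]{Oh}, applied to the simply connected algebraic cover of $G$, gives for $K$-finite $v,w\in L_0^2$, every strongly orthogonal system $\cO$ and every $\eta>0$
\begin{equation}\label{eq:oh}
|\langle\pi(e^Z)v,w\rangle|\ll_{v,w,\eta}\exp\Big(-\big(\tfrac12-\eta\big)\sum_{\gamma\in\cO}|\gamma(Z)|\Big)\qquad(Z\in\fa^+).
\end{equation}
Next, suppose that a unitary representation of $H=\SL(2,\R)^k$ has a dense subspace whose matrix coefficients lie in $L^{2+\eta}(H)$ for all $\eta>0$. By Cowling, Haagerup and Howe \cite[Theorems 1 and 2]{CHH}, the matrix coefficient of any two unit eigenvectors of $\mathrm{SO}(2)^k$ is then bounded by the Harish-Chandra function $\Xi_H$. On each factor, $\Xi(\mathrm{diag}(e^t,e^{-t}))\ll(1+|t|)e^{-|t|}$.

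\begin{lem}\label{lem:gap}
There is an $M$-invariant probability measure $\xi$ supported in $B_\eps aB_\eps$ such that
\[\big\|\pi(\xi)|_{L_0^2}\big\|\ll(1+\|Y\|)^r\prod_{\gamma\in\cO}e^{s-\gamma(Y)/2p}.\]
\end{lem}
\begin{proof}
The roots in $\cO$ give commuting $\mathfrak{sl}_2$-triples, which we choose compatible with the Cartan involution. As $G$ is linear, they define a homomorphism from $H=\SL(2,\R)^\cO$ to $G$, sending $\mathrm{SO}(2)^\cO$ into $K$. The Weyl group permutes the strongly orthogonal systems up to signs, so \eqref{eq:oh} holds for all $Z\in\fa$. Hence the $K$-finite coefficients of $L_0^2$ lie in $L^{2+\eta}(H)$ for all $\eta>0$.

Let $\chi$ be the uniform probability measure on a box of side $\asymp\eps$ in $\mathrm{SO}(2)^\cO$ whose image lies in $B_\eps$. Expand two unit vectors of $L_0^2$ into eigenvectors of $\mathrm{SO}(2)^\cO$. The Cauchy--Schwarz inequality and Parseval's formula give, for $h\in H$,
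\[\big\|\pi(\chi*\delta_h*\chi)|_{L_0^2}\big\|\leq\Xi_H(h)\sum_{j\in\Z^\cO}|\widehat\chi(j)|^2\ll\eps^{-|\cO|}\,\Xi_H(h).\]
Now $a=ha'$, where $h=\exp\sum_\gamma\frac{\gamma(Y)}{2p}\gamma^\vee$ and $a'$ commutes with the image of $H$. So $\chi*\delta_a*\chi$ satisfies the required bound. Let $\xi$ be the average of its $M$-conjugates.
\end{proof}

\subsection{Products of perturbed steps}

\begin{defin}
A pair of $M$-invariant probability measures $\phi_+$ on $N\cap B_1$ and $\phi_-$ on $N^-\cap B_1$ is \emph{admissible} if $a^{-1}(\operatorname{supp}\phi_+)a\subset B_\eps$ and $a(\operatorname{supp}\phi_-)a^{-1}\subset B_\eps$.
\end{defin}

Fix such a pair. Let $A_1:=\exp B_\fa(0,1)$. Let $\lambda_0$ be the Haar probability measure of $M$, and $\lambda_1$ the restriction of $\mathrm dl$ to $A_1M$. Put
\[\nu:=(\phi_+*\xi*\theta_\eps*\phi_-)^{*p},\qquad S_i:=\big\|\pi(\theta_\eps*\phi_-*\lambda_i*\phi_+)\big\|_p\quad(i=0,1),\]
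\begin{equation}\label{eq:E}
\cE:=(1+\|Y\|)^{pr}\,S_0^{p-1}S_1\prod_{\gamma\in\cO}e^{ps-\gamma(Y)/2}.
\end{equation}

\begin{lem}\label{lem:support}
The measure $\nu$ is supported in $B_{C\eps}e^YB_{C\eps}$.
\end{lem}
\begin{proof}
Let $u\in\operatorname{supp}\phi_+$ and $v\in\operatorname{supp}\phi_-$. Then
\[uav=\big(u(ava^{-1})u^{-1}\big)\,a\,(a^{-1}ua)\in B_{C\eps}aB_\eps.\]
Since $u$ and $v$ are bounded, each of the $p$ factors of $\nu$ is supported in $B_{C\eps}aB_{C\eps}$. Next let $a_1,a_2\in\exp\fa^+$ and $b\in B_{C\eps}$. Write $b=n^-ln$ in $N^-\cdot AM\cdot N$, with all three factors at distance $O(\eps)$ from $e$. Then $a_1ba_2=(a_1n^-a_1^{-1})\,l\,a_1a_2\,(a_2^{-1}na_2)$, and both conjugates are at distance $O(\eps)$ from $e$. Apply this $p-1$ times.
\end{proof}

A \emph{weight} is a bounded measurable function $\psi\geq0$ on $AM$, vanishing outside $A_1M$, such that each $m\mapsto\psi(e^Zm)$ is a linear combination of matrix coefficients of the representation of $M$ on $\bigwedge^*(\fn\oplus\fn)$. Constants and the functions $m\mapsto D(e^Zm)$ are such combinations. We view a weight as the measure $\psi\dd l$.

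\begin{prop}\label{prop:trace}
Let $\psi$ be a weight, $\kappa$ an $M$-invariant probability measure supported in $B_{C\eps}$, and $\Psi:=\kappa*\nu*\psi*\kappa\in C_c^\infty(G)$. Then for every continuous $f$,
\[\Big|\tr\big(f\pi(\Psi)\big)-m_\Gamma(f)\int\psi\dd l\Big|\ll\|f\|_\infty\|\psi\|_\infty\,\cE.\]
\end{prop}
\begin{proof}
Let $P_0$ be the orthogonal projection onto $L^2_0$. It commutes with $\pi$, and the quantity to be bounded is $\tr(f\pi(\Psi)P_0)$. Let $\mathsf e$ be the sum of the central idempotents of $M$ attached to the distinct irreducible constituents of $\bigwedge^*(\fn\oplus\fn)_\C$. Then $\mathsf e*\psi=\psi$ and $|\mathsf e|\ll\lambda_0$, and $\mathsf e$ commutes with all $M$-invariant measures. Put
\[R:=\pi(\xi)P_0,\qquad Q:=\pi(\theta_\eps*\phi_-*\mathsf e*\phi_+),\qquad Q':=\pi(\theta_\eps*\phi_-*\psi*\kappa)\,f\,\pi(\kappa*\phi_+).\]
By cyclicity of the trace and H\"older's inequality,
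\[\big|\tr(f\pi(\Psi)P_0)\big|=\big|\tr\big((RQ)^{p-1}RQ'\big)\big|\leq\|R\|^p\,\|Q\|_p^{p-1}\,\|Q'\|_p .\]
Lemma \ref{lem:gap} bounds $\|R\|$, and the majorant property gives $\|Q\|_p\ll S_0$. The kernel of $Q'$ is dominated by $\|f\|_\infty\|\psi\|_\infty$ times that of $\pi(\theta_\eps*\phi_-*\lambda_1*\kappa*\kappa*\phi_+)$. Moving the two factors $\kappa$ to the left by bounded conjugations, we see that this measure is $\ll\theta_{C\eps}*\phi_-*\lambda_1*\phi_+$. Finally $\theta_{C\eps}$ is dominated by a constant times a sum of $O(1)$ left translates of $\theta_\eps$. Hence $\|Q'\|_p\ll\|f\|_\infty\|\psi\|_\infty S_1$.
\end{proof}

\section{Counting periods in thin sets}\label{sec:thin}

The next bound requires no distance from the walls.

\begin{lem}\label{lem:thin}
Let $\Omega\subset B_\fa(Y,\frac12)$, and let $\Omega_\eps$ be its closed $\eps$-neighbourhood in $\fa$. Then
\[\mu_\Omega(1)\ll e^{2\rho(Y)}\big(\Leb(\Omega_\eps)+\cE\big).\]
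\end{lem}
\begin{proof}
Apply Proposition \ref{prop:trace} with $f=1$, with $\psi$ the indicator function of $\exp(\Omega_\eps-Y)M$, and with $\kappa=\theta_{C'\eps}$ for a large constant $C'$. All terms in \eqref{eq:trace} are non-negative. By Lemma \ref{lem:geom}, it suffices to prove that $\Orb_l(\Psi)\gg e^{-2\rho(Y)}$ whenever $\log l\in\Omega\cap\fa^{++}$.

Fix such an $l$, and $y\in B_\eps$. The $l_1\in AM$ with $d(e^Yl_1,l)\leq\eps$ form a set of measure $\gg\eps^{\dim AM}$, on which $\psi=1$. For such $l_1$ and $g\in\operatorname{supp}\nu$, Lemma \ref{lem:support} gives $gl_1=b_1lb_2$ with $b_1,b_2\in B_{C\eps}$. A change of variables gives
\[(\kappa*\delta_{gl_1}*\kappa)(yly^{-1})=\int_G\kappa(yk^{-1}b_1^{-1})\,\kappa(b_2^{-1}l^{-1}kly^{-1})\dd k.\]
If $C'$ is large, the integrand is $\gg\eps^{-2\dim G}$ on $B_\eps\cap lB_\eps l^{-1}$. In exponential coordinates one sees that this set has volume $\gg\eps^{\dim G}e^{-2\rho(Y)}$. Therefore
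\[\Psi(yly^{-1})\gg\eps^{\dim AM-\dim G}e^{-2\rho(Y)}.\]
The same holds for the $M$-conjugates of $l$, and the image of $B_\eps$ in $G/AM$ has measure $\gg\eps^{\dim G-\dim AM}$.
\end{proof}

\section{A closing lemma near the walls}\label{sec:closing}

Put $\omega(Z):=\min(1,\min_{\alpha\in\Pi}\alpha(Z))$, a concave function on $\fa$, and $\omega(l):=\omega(\log l)$. On $AM=A\times M$ we use the induced Riemannian metric, which is bi-invariant.

\begin{lem}\label{lem:closing}
Let $C_0$ be a sufficiently large constant and $\mathcal U:=\{l\in e^YA_1M:\omega(l)>C_0\eps\}$. For every $g\in\operatorname{supp}\nu$ there is a smooth injective map $c_g:\mathcal U\to A^{++}M$ with the following properties, where the implied constants do not depend on $C_0$.
\begin{itemize}
\item[(i)] $ge^{-Y}l=x\,c_g(l)\,x^{-1}$ for some $x\in G$ with $d(x,e)\ll\eps/\omega(l)$.
\item[(ii)] $d(c_g(l),l)\ll\eps$, and the Jacobian of $c_g$ at $l$ is $1+O(\eps/\omega(l))$.
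\item[(iii)] The image of $c_g$ contains every point at distance more than $C_0\eps$ from $AM\setminus\mathcal U$.
\end{itemize}
\end{lem}
\begin{proof}
Write $g=b_1e^Yb_2$ as in Lemma \ref{lem:support}. Put $l_1:=e^{-Y}l$, $b_3:=l_1^{-1}b_2l_1$ and $\omega:=\omega(l)$. Conjugation by $b_3$ takes $gl_1$ to $b(l)\,l$, where $b(l):=b_3b_1$. Both $d(b(l),e)$ and the derivative of $l\mapsto b(l)$ are $O(\eps)$.

For $b$ near $e$ and $v$ in the closed unit ball of $\fn^-$, decompose
\[b\,e^v=e^{\Phi(b,v)}\,n(b,v)\,\zeta(b,v)\in N^-\cdot N\cdot AM .\]
These maps are smooth, and equal $(v,e,e)$ when $b=e$. So for $b=b(l)$ they are $O(\eps)$-close to $(v,e,e)$ in the $C^1$ norm in $v$. We have $\|\Ad(l)|_{\fn^-}\|\leq e^{-\omega}$. Hence the map $v\mapsto\Phi(b(l),\Ad(l)v)$ has Lipschitz constant at most $e^{-\omega}(1+C\eps)\leq1-\omega/4$ on the unit ball, and it moves $0$ by $O(\eps)$. It has a unique fixed point $v=v(l)$ there, smooth in $l$, and $\|v\|\ll\eps/\omega$. Evaluating $n$ and $\zeta$ at $(b(l),\Ad(l)v)$, we obtain
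\[e^{-v}\,b(l)\,l\,e^v=n\,c,\qquad c=c_g(l):=\zeta\,l.\]
Here $d(\zeta,e)\ll\eps$, so $\omega(c)\geq\omega/2$. The same contraction argument in $\fn$ gives a fixed point $y\in N$ of $y\mapsto n^{-1}c^{-1}yc$, with $d(y,e)\ll\eps/\omega$. Then $nc=(ny)\,c\,(ny)^{-1}$. This proves (i).

Differentiating the fixed point equation in $l$ gives $\|\mathrm dv\|\ll\omega^{-1}(\eps+\|v\|)\ll\eps/\omega^2$. As a function of $l$, the element $\zeta$ therefore has derivative
\[\ll\eps+\eps(\|v\|+\|\mathrm dv\|)\ll\eps/\omega.\]
This proves (ii). The set $\mathcal U$ is the product of a convex set and $M$, so $l\mapsto\zeta(l)$ is $\frac12$-Lipschitz on $\mathcal U$ when $C_0$ is large. The equation $c_g(l)=l'$ is the fixed point equation of the contraction $l\mapsto\zeta(l)^{-1}l'$. Injectivity and (iii) follow.
\end{proof}

\section{Local equidistribution of flats}\label{sec:local}

\begin{prop}\label{prop:local}
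For every admissible pair, every convex set $\Omega\subset\fa^{++}\cap B_\fa(Y,\frac14)$ and every Lipschitz $f$,
\[\Big|\mu_\Omega(f)-m_\Gamma(f)\int_\Omega J\Big|\ll(1+s)\,e^{2\rho(Y)}\,(e^{-s}+\cE)\,|f|_{Lip}.\]
\end{prop}
\begin{proof}
Let $\Omega':=\Omega\cap\{\omega\geq2C_0\eps\}$, which is convex, and let $\Delta$ be the closed $C_0\eps$-neighbourhood of $\partial\Omega'$. Define a weight by $\psi(e^{-Y}l):=D(l)\mathbf 1_{\Omega'}(\log l)$, and put $\Psi:=\nu*\psi$. We have $\|\psi\|_\infty\ll e^{2\rho(Y)}$ and $\int\psi=\int_{\Omega'}J=\int_\Omega J+O(\eps e^{2\rho(Y)})$. By Proposition \ref{prop:trace} with $\kappa=\delta_e$, it remains to compare $\tr(f\pi(\Psi))$ with $\mu_\Omega(f)$.

By Lemma \ref{lem:closing}, the support of $\Psi$ consists of loxodromic elements, and \eqref{eq:weyl} becomes
\[\int h(l)D(l)\Orb_l(\Psi)\dd l=\int\!\!\int_{\log l\in\Omega'}h(c_g(l))D(l)\dd l\dd\nu(g).\]
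The gradient of $\log D$ is $O(1/\omega)$. By Lemma \ref{lem:closing}(ii) and (iii), the image of the measure $\mathbf 1_{\Omega'}(\log l)D(l)\dd l$ under $c_g$ thus has a density with respect to $D(l)\dd l$ which is
\begin{equation}\label{eq:density}
1+O(\eps/\omega(l))\ \text{ if }\log l\in\Omega'\setminus\Delta,\qquad O(1)\ \text{ if }\log l\in\Delta,\qquad0\ \text{ otherwise}.
\end{equation}
These bounds depend only on $\log l$, so they survive averaging over $g$ and over $M$-conjugation. Hence $\Orb_l(\Psi)$ satisfies \eqref{eq:density} almost everywhere, and everywhere by continuity.

By Lemma \ref{lem:closing}(i), we may apply Lemma \ref{lem:geom} with $t\ll\eps/\omega(l_\gamma)$. Splitting the values of $\omega$ dyadically, we get
\[\big|\tr(f\pi(\Psi))-\mu_\Omega(f)\big|\ll|f|_{Lip}\Big(\mu_{\Delta\cup(\Omega\setminus\Omega')}(1)+\sum_{1\leq2^j\leq1/\eps}2^j\eps\;\mu_{\Omega\cap\{\omega\leq2^{-j}\}}(1)\Big).\]
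The $\eps$-neighbourhood of $\Delta\cup(\Omega\setminus\Omega')$ has measure $O(\eps)$, by convexity. That of $\Omega\cap\{\omega\leq2^{-j}\}$ has measure $O(2^{-j})$. Lemma \ref{lem:thin} finishes the proof.
\end{proof}

For $p=2$ the quantity $\cE$ can be bounded explicitly. Write $x_+:=\max(x,0)$ and
\[\cL_\cO(Y,s):=\frac{rs}2+\sum_{\alpha\in\Sigma^+}m_\alpha\big(2s-\alpha(Y)\big)_+-\sum_{\gamma\in\cO}\Big(\frac{\gamma(Y)}2-2s\Big).\]

\begin{theorem}\label{thm:local}
Suppose that $\cL_\cO(Y,s)+s\leq0$. Then for $\Omega$ and $f$ as in Proposition \ref{prop:local},
\begin{equation}\label{eq:local}
\Big|\mu_\Omega(f)-m_\Gamma(f)\int_\Omega J\Big|\ll(1+s+\|Y\|)^C\,e^{2\rho(Y)-s}\,|f|_{Lip}.
\end{equation}
In particular \eqref{eq:local} always holds with $s=0$.
\end{theorem}
\begin{proof}
Take $p=2$ and $t_\alpha:=\min(1,e^{\alpha(Y)/2-s})$. Let $\phi_\pm$ be the image under $\exp$ of the uniform measure on the product of the balls of radius $c_1t_\alpha$ in $\fg_{\pm\alpha}$, $\alpha\in\Sigma^+$. The pair is admissible if the constant $c_1$ is small.

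The function $q_i:=\theta_\eps*\phi_-*\lambda_i*\phi_+$ has bounded mass and is supported in a fixed compact set. So boundedly many terms contribute to the kernel of $\pi(q_i)$, and $S_i^2\ll\|q_i\|^2_{L^2(G)}\ll\|q_i\|_\infty$. The product map $N^-\times AM\times N\to G$ is an open embedding, hence bi-Lipschitz on compact sets. The condition $vlu\in B_\eps g$ therefore confines each of $v,l,u$ to a ball of radius $O(\eps)$. It follows that
\[S_0^2\ll\eps^{-r}\prod_\alpha t_\alpha^{-2m_\alpha},\qquad S_1^2\ll\prod_\alpha t_\alpha^{-2m_\alpha}.\]
By \eqref{eq:E}, $\cE\ll(1+\|Y\|)^{2r}e^{\cL_\cO(Y,s)}$, and Proposition \ref{prop:local} applies.
\end{proof}

To use \eqref{eq:local} for a ball or a parallelotope of size $T$, we cut its intersection with $\fa^{++}$ by a grid into $O(T^r)$ convex \emph{cells} of diameter less than $\frac14$, and choose a point $Y$ in each cell.

\section{The best exponent}\label{sec:best}

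\subsection{The second main term}

By the integration formula for the Cartan decomposition, there is a constant $C_G>0$ such that
\[C_G\vol(D_T)=\int_{B_\fa^{++}(0,T)}e^{2\rho(Y)}\prod_{\alpha\in\Sigma^+}\big(1-e^{-2\alpha(Y)}\big)^{m_\alpha}\dd Y.\]
Comparing leading terms will show that this is the constant in \eqref{eq:DL}. For $v\in\fa^*$ let $I_T(v)$ be the integral of $e^{v(Y)}$ over $B_\fa^{++}(0,T)$. Clearly $I_T(v)\ll T^re^{\|v\|T}$.

\begin{lem}\label{lem:laplace}
Let $\alpha\in\Pi$. Suppose that $\langle v,\alpha\rangle\geq0$ and that $\langle v,\alpha'\rangle>0$ for all other $\alpha'\in\Pi$. As $T\to\infty$, we have $I_T(v)\asymp T^{(r-1)/2}e^{\|v\|T}$ and $I_T(v-\alpha)=o(I_T(v))$. If $\langle v,\alpha\rangle=0$, then $I_T(v-\alpha)\asymp T^{(r-2)/2}e^{\|v\|T}$.
\end{lem}
\begin{proof}
Write $Y=(T-t)v/\|v\|+W$ with $W\perp v$, so that $e^{v(Y)}=e^{\|v\|(T-t)}$. The domain of integration lies in $\{t\geq0,\ \|W\|^2\leq2tT\}$. For large $T$ it contains $\{1\leq t\leq2,\ \|W\|^2\leq T,\ \alpha(W)>0\}$. This gives the size of $I_T(v)$. If $\langle v,\alpha\rangle=0$, then $\alpha(Y)=\alpha(W)>0$, and the factor $e^{-\alpha(W)}$ removes one factor $\sqrt T$ from both bounds. If $\langle v,\alpha\rangle>0$, then $\alpha(Y)\gg T$ for $t\leq\sqrt T$, while the range $t>\sqrt T$ is negligible.
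\end{proof}

\begin{prop}\label{prop:second}
For every $G$ there is $b\in\{\frac{r-2}2,\frac{r-1}2\}$ such that $|V(T)-C_G\vol(D_T)|\asymp T^be^{\delta_1T}$ as $T\to\infty$.
\end{prop}
\begin{proof}
The difference of the two densities is $e^{2\rho}$ times a polynomial without constant term in the variables $x_\alpha=e^{-\alpha}\in[0,1]$, $\alpha\in\Pi$.

A monomial involving two distinct variables contributes $O(I_T(2\rho-\alpha-\alpha'))$. This is negligible, because $\|2\rho-\alpha-\alpha'\|<\delta_1$. Indeed, if $m_\alpha=1$, then \eqref{eq:rho} and $\langle\alpha,\alpha'\rangle\leq0$ give $\|2\rho-\alpha-\alpha'\|<\|2\rho-\alpha\|$. If both multiplicities are at least two, the vector is the midpoint of $2\rho-2\alpha$ and $2\rho-2\alpha'$.

The part of the polynomial involving only $x=x_\alpha$ is
\[\int_M\det(1-x\Ad(m)|_{\fg_\alpha})^2\det(1-x^2\Ad(m)|_{\fg_{2\alpha}})^2\dd m-(1-x^2)^{m_\alpha}(1-x^4)^{m_{2\alpha}}.\]
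We evaluate its contribution using \eqref{eq:rho}, \eqref{eq:mult} and Lemma \ref{lem:laplace}.
\begin{itemize}
\item[(a)] If $m_\alpha=1$ and $M$ acts non-trivially on $\fg_\alpha$, this part is $2x^2$. As $2\rho-\alpha\perp\alpha$, the contribution is positive and $\asymp T^{(r-2)/2}e^{\|2\rho-\alpha\|T}$.
\item[(b)] If $m_\alpha=1$ and $M$ acts trivially, it is $-2x+2x^2$. The contribution is negative, of size $\asymp T^{(r-1)/2}e^{\|2\rho-\alpha\|T}$.
\item[(c)] If $m_\alpha\geq2$, there is no linear term, and the coefficient of $x^2$ is
\[m_\alpha+\dim\big(\textstyle\bigwedge^2(\fg_\alpha\oplus\fg_\alpha)\big)^M-2\dim\fg_{2\alpha}^M\geq2+1-2>0.\]
The contribution is positive and $\asymp T^{(r-1)/2}e^{\|2\rho-2\alpha\|T}$.
\end{itemize}
The largest exponent is $\delta_1$, and it remains to exclude cancellation. By \eqref{eq:rho},
\begin{equation}\label{eq:q}
\delta_0^2-\|2\rho-\min(m_\alpha,2)\alpha\|^2=
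\begin{cases}\|\alpha\|^2&\text{if }m_\alpha=1,\\4(m_\alpha+2m_{2\alpha}-1)\|\alpha\|^2&\text{if }m_\alpha\geq2.\end{cases}
\end{equation}
The squared lengths of simple roots have ratio at most $3$, so (b) and (c) never have the same exponent. Cases (a) and (b) have different powers of $T$.
\end{proof}

\subsection{The ball domain}

\begin{proof}[Proof of Theorems \ref{thm:count} and \ref{thm:equi}]
By Proposition \ref{prop:second}, we only need the displayed formula of Theorem \ref{thm:equi}. Its validity is unaffected by rescaling the inner product. Put $s(Y):=2\rho(Y)-\delta_1\|\rho\|$. We claim that it suffices to find $\cO$ such that
\begin{equation}\label{eq:crit}
\cL_\cO(Y,s(Y))+s(Y)<0\quad\text{for all }Y\in\fa^+\text{ with }\|Y\|\leq\|\rho\|\text{ and }s(Y)\geq0 .
\end{equation}
Indeed, by compactness there is then $\eta_1>0$ such that $s_1(Y):=(s(Y)+\eta_1)_+$ satisfies $\cL_\cO(Y,s_1(Y))+s_1(Y)\leq0$ for all $Y\in\fa^+$ with $\|Y\|\leq\|\rho\|$. Moreover $2\rho(Y)-s_1(Y)\leq\delta_1\|\rho\|-\eta_1$. The function $\cL_\cO$ is homogeneous, so we may dilate $(Y,s_1(Y))$ by $T/\|\rho\|$. Theorem \ref{thm:local} then bounds the error in every cell by $O(T^Ce^{(\delta_1-\eta_1/\|\rho\|)T}|f|_{Lip})$. Summing over the cells proves the claim.

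Let $Y$ be as in \eqref{eq:crit}, and put $s:=s(Y)$, $s_0:=s(\rho)$ and $Z:=\rho-Y$. The inequality $\|Y\|\leq\|\rho\|$ means that $\|Z\|^2\leq2\langle\rho,Z\rangle$. Hence
\begin{equation}\label{eq:Z}
0\leq s\leq s_0-\|Z\|^2,\qquad s_0=\frac{\delta_0\,(\delta_0^2-\delta_1^2)}{2(\delta_0+\delta_1)}.
\end{equation}

\emph{Groups of large dimension.} In this paragraph the implied constants are absolute. We may assume that $\fg$ is classical. Realise its restricted root system in the usual way, with orthonormal vectors $e_i$ and simple roots $\alpha_1,\dots,\alpha_r$. The root $\alpha_1=e_1-e_2$ has multiplicity at most $4$, and $2\alpha_1$ is not a root. So $\delta_0^2-\delta_1^2\leq24$ by \eqref{eq:q}, and both $s$ and $\|Z\|^2$ are at most $12$. A positive root with $\alpha(Y)<2s$ thus satisfies $\langle\rho,\alpha\rangle=O(1)$. By \eqref{eq:rho} its height and multiplicity are bounded, and there are $O(r)$ such roots. Therefore
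\[\cL_\cO(Y,s)+s\leq O(r)-\tfrac12\sum_{\gamma\in\cO}\langle\rho,\gamma\rangle .\]
Let $\cO$ consist of the roots $e_i-e_{r+2-i}$ in type $A$, and $e_{2i-1}+e_{2i}$ in the other types, for $1\leq i\leq\lceil r/8\rceil$. These have height $\gg r$, and outside type $A$ they involve $\alpha_r$. So $\langle\rho,\gamma\rangle\gg r+m_{\alpha_r}$ for $\gamma\in\cO$, by \eqref{eq:rho}. As $r+m_{\alpha_r}$ tends to infinity with $\dim\fg$, condition \eqref{eq:crit} holds for all but finitely many $\fg$.

\emph{Split groups.} Give the short roots squared length $2$, so that $\delta_1^2=\delta_0^2-2$. With $\beta$ the highest root, we have the following values.
\[\begin{array}{c|cccccccc}
&A_r&B_r&C_r&D_r&F_4&E_6&E_7&E_8\\\hline
\delta_0^2&\frac{r(r+1)(r+2)}3&\frac{2r(4r^2-1)}3&\frac{2r(r+1)(2r+1)}3&\frac{2r(r-1)(2r-1)}3&312&312&798&2480\\[2pt]
\langle\rho,\beta\rangle&r&4r-4&2r&2r-3&16&11&17&29
\end{array}\]
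For the types listed in Theorem \ref{thm:count}, $\delta_1^2\geq9(r+2)$. Thus $2s_0=1+\sigma$, with $\sigma=2/(\delta_0+\delta_1)^2\leq1/(18(r+2))$.

Let $\mathcal S:=\{\alpha\in\Sigma^+:\alpha(Y)<2s\}$. A positive root which is not a short simple root has $\langle\rho,\alpha\rangle\geq2$ and $\|\alpha\|\leq2$. For such a root, \eqref{eq:Z} gives $2s-\alpha(Y)\leq\sigma-1-2\|Z\|^2+2\|Z\|<0$. So $\mathcal S$ consists of short simple roots, for which $\langle\rho,\alpha\rangle=1$.

Take $\cO=\{e_1-e_{r+1},e_2-e_r\}$ in type $A$, and $\cO=\{\beta\}$ otherwise. Put
\[j:=|\mathcal S|,\qquad k:=|\cO|,\qquad h:=\frac r2+1+2j+2k\leq\frac52(r+2),\qquad w:=\sum_{\alpha\in\mathcal S}\alpha+\frac12\sum_{\gamma\in\cO}\gamma.\]
Then $\cL_\cO(Y,s)+s=hs-\langle w,\rho\rangle+\langle w,Z\rangle$. By \eqref{eq:Z} this is at most $hs_0-\langle w,\rho\rangle+\|w\|^2/4h$. Since $h\sigma/2<0.07$, we get
\begin{equation}\label{eq:split}
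\cL_\cO(Y,s)+s\leq0.07+\frac{r+2}4-\frac12\sum_{\gamma\in\cO}\big(\langle\rho,\gamma\rangle-2\big)+\frac{\|w\|^2}{4h}.
\end{equation}
Distinct simple roots have non-positive inner products, so $\|w\|^2\leq(\sqrt{2j}+\sqrt k)^2\leq3(j+k)$. The last term of \eqref{eq:split} is therefore at most $3/8$. For every listed type except $A_5$, the sum over $\cO$ is at least $r/2+2$; in type $A_r$ it equals $2r-6$. The right side is then at most $0.07-\frac12+\frac38<0$.

In type $A_5$, the set $\mathcal S$ has at most three connected components in the Dynkin diagram, and $\sum_\cO\gamma=(1,1,0,0,-1,-1)$. Hence $\|w\|^2\leq\min(2j,6)+3$, while $4h=30+8j$. The right side of \eqref{eq:split} is at most $0.07+\frac74-2+\frac16<0$.
\end{proof}

\subsection{The parallelotope domain}

\begin{proof}[Proof of Theorem \ref{thm:para}]
The group $M$ acts on the positive root spaces by non-trivial, pairwise distinct sign characters. Hence on $\fa^+$
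\[J=e^{2\rho}\Big(1+\sum_{\alpha\in\Pi}e^{-2\alpha}+O\Big(\sum_{\alpha\in\Pi}e^{-3\alpha}\Big)\Big).\]
We have $n_\alpha\geq n-1$. Integrating in the coordinates $\alpha(Y)$ shows that $e^{-\delta_\cP T}\int_{T\cP}J$ equals the stated coefficient of $m_\Gamma(f)$, up to $O(e^{-3t})$, where $t:=a_{\min}T$.

On a cell with $2\rho(Y)\leq\delta_\cP T-3t$, apply Theorem \ref{thm:local} with $s=0$. On any other cell, $\alpha(Y)\geq(1-3/n_\alpha)t\geq0.96\,t$ for all $\alpha\in\Pi$. There we take $s=2.1\,t$ and $\cO=\{e_i-e_{n+1-i}:i\leq n/2\}$. There are at most $r$ roots of each height, and $\sum_{h\geq1}(4.2-0.96h)_+=7.2$. So
\[\frac{\cL_\cO(Y,s)+s}t\leq1.05\,r+2.1+7.2\,r-0.48\Big\lfloor\frac{n^2}4\Big\rfloor+2.1\,n\leq n(10.35-0.12\,n)<0.\]
The total error is $O_\cP(T^Ce^{\delta_\cP T-2.1t}|f|_{Lip})$.
\end{proof}

\section{A rate of the optimal order}\label{sec:rate}

Let $\beta$ be the highest root, and put
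\[\Theta:=\big\{\alpha\in\Sigma^+:\langle\rho,\alpha\rangle\geq\langle\rho,\beta\rangle/100\big\},\qquad\fu^\pm:=\bigoplus_{\alpha\in\Theta}\fg_{\pm\alpha}.\]
The spaces $\fu^\pm$ are subalgebras normalised by $AM$. We shall perturb only in these directions, and recover the others from commutators.

\subsection{Matrix products in the Lie algebra}

\begin{defin}
A \emph{matrix product} is a triple of linear maps
\[\mathsf u:\Mat_{d\times q}(\C)\to\fu^+_\C,\qquad\mathsf v:\Mat_{q\times d'}(\C)\to\fu^-_\C,\qquad\mathsf z:\Mat_{d\times d'}(\C)\to\fg_\C,\]
with $\mathsf u,\mathsf v$ injective and $q\geq d+d'-1$, such that $[\mathsf u(X),\mathsf v(X')]=\mathsf z(XX')$. Its \emph{image} is that of $\mathsf z$.
\end{defin}
By transposition, the roles of $\fu^+$ and $\fu^-$ may be exchanged.

\begin{lem}\label{lem:products}
There is an absolute integer $k_0$ with the following property. For every $G$, there are at most $k_0$ matrix products whose images, together with $\fu^\pm_\C$ and $\fm_\C$, span a subspace of codimension at most $k_0$ in $\fg_\C$.
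\end{lem}
\begin{proof}
All constants in this proof are absolute. The claim is trivial when $\dim\fg$ is bounded. So we may assume that $\fg_\C$ is $\fh$ or $\fh\oplus\fh$, where $\fh$ is $\mathfrak{sl}(E)$, $\mathfrak{so}(E)$ or $\mathfrak{sp}(E)$ and $n:=\dim E$ is large. We treat each copy of $\fh$ separately.

Let $E_0\subset E$ be the subspace killed by $\fa$. Its dimension is at most $2$, unless $\fg$ is an indefinite orthogonal, unitary or quaternionic unitary algebra. In those cases $\fh\cap\End(E_0)\subset\fm_\C$. The tables of restricted root multiplicities show that a suitable positive multiple $H\in\fa$ of $\rho$ has eigenvalues $y_1\geq\dots\geq y_n$ on $E$ as follows: the middle $\dim E_0$ of them vanish, and all others satisfy $y_i=n/2-i+O(1)$. Put $h:=\beta(H)/100=n/100+O(1)$. Then $\fu^+_\C$ (resp.\ $\fu^-_\C$) is the sum of the eigenspaces of $\operatorname{ad}H$ with eigenvalue $\geq h$ (resp.\ $\leq-h$).

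For $I\subset\R$, let $E_I$ be the sum of the eigenspaces of $H$ with eigenvalue in $I$. For $X\in\End(E)$ put $\widehat X:=X$ if $\fh=\mathfrak{sl}(E)$, and $\widehat X:=X-X^\dagger$ otherwise, where $\dagger$ is the adjoint for the bilinear form. Consider the $103$ intervals $I=[(j-1)h,(j+1)h]$ with $|j|\leq51$. Any two eigenvalues at distance less than $h$ lie in a common one. So the spaces $\widehat{\mathfrak{sl}(E_I)}$ and $\fu^\pm_\C\cap\fh$ span a subspace of codimension at most $103$ in $\fh$. It remains to span each $\widehat{\mathfrak{sl}(E_I)}$ not contained in $\fm_\C$ by $O(1)$ matrix products.

We first find a set $I'$, lying on one side of $I$ at distance at least $h$, with $I'\cap(-I)=\emptyset$ and $\dim E_{I'}\geq n/10$. Suppose that $\dim E_0\geq n/10$. Then all non-zero eigenvalues exceed $3h$ in modulus. So either $E_I\subset E_0$, and there is nothing to do, or $I'=\{0\}$ works. Suppose that $\dim E_0<n/10$. For $j\geq0$ take $I'=(-\infty,-6h]\setminus(-I)$, for which $\dim E_{I'}\geq n/2-8h-O(1)$. The case $j<0$ is symmetric.

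Let $W\subset E_I$ be a subspace, $X\in\Hom(E_{I'},W)$ and $X'\in\Hom(E_I/W,E_{I'})$. Extend $X$ and $X'$ by zero on the other eigenspaces. One of $\widehat X,\widehat{X'}$ lies in $\fu_\C^+$ and the other in $\fu_\C^-$. We have $X'X=0$. In the orthogonal and symplectic cases, the condition $I'\cap(-I)=\emptyset$ ensures that $X\mapsto\widehat X$ and $X'\mapsto\widehat{X'}$ are injective, and that the products of $X$ with $X'^\dagger$ and of $X^\dagger$ with $X'$ vanish in either order. Hence in all cases
\[[\widehat X,\widehat{X'}]=\widehat{XX'}.\]
Cut $\Hom(E_I/W,W)$ into $O(1)$ blocks with both sides at most $n/20$. This shows that its image in $\fh$ is spanned by $O(1)$ matrix products.

Finally, the orthogonal of $\Hom(E_I/W,W)$ in $\End(E_I)$, for the trace form, is the stabiliser of $W$. So it suffices to use the classical fact that there are five subspaces whose common stabiliser consists of the scalars. Identify $E_I$ with the functions on $\Z/d\Z$. Take the $\pm1$-eigenspaces of the reflections $i\mapsto-i$ and $i\mapsto1-i$, and the line of functions supported at $0$. An endomorphism preserving them commutes with the translations and preserves this line, so it is scalar.
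\end{proof}

\subsection{A small ball estimate}

Let $k:=k_0+1$. For $u_j\in\fu^+$ and $v_j\in\fu^-$ consider the word
\[\mathsf w:=e^{v_0}e^{u_1}e^{v_1}\cdots e^{u_k}e^{v_k}.\]

\begin{lem}\label{lem:smallball}
In a fixed small neighbourhood of $0$ in $(\fu^+)^k\times(\fu^-)^{k+1}$, the set where $\mathsf w\in B_tM$ has Lebesgue measure $\ll t^{\dim G/M-k}$, for $0<t\leq1$.
\end{lem}

For a holomorphic germ $P$ at $0$, let $\lct(P)$ be the supremum of the $x$ such that $|P|^{-2x}$ is integrable near $0$. By Demailly and Koll\'ar, $\lct$ does not increase under restriction to a linear subspace \cite[Proposition 2.2]{DK}, and it is lower semicontinuous for uniform convergence near $0$ \cite[Theorem 0.2(3)]{DK}. Give positive weights to the coordinates, and call \emph{initial form} of $P$ its part of lowest weight. The initial form is a limit of rescalings of $P$, so its threshold is at most $\lct(P)$. A squarefree monomial has threshold $1$.

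\begin{proof}
Let $\Phi:=\log\mathsf w\bmod\fm_\C$, a holomorphic germ in the complexified variables. Let $(\mathsf u_j,\mathsf v_j,\mathsf z_j)_{j\leq k_0}$ be given by Lemma \ref{lem:products}, with empty matrices if there are fewer than $k_0$ products. Restrict $\Phi$ to the linear subspace
\[v_0=0,\qquad u_1+\dots+u_j=\mathsf u_j(X_j),\qquad v_j=\mathsf v_j(X_j')\qquad(1\leq j\leq k_0).\]
Coordinates on it are given by the entries of $X_j,X_j'$ and by $U:=\sum_{j\leq k}u_j$ and $U':=\sum_{j\leq k}v_j$. By the Baker--Campbell--Hausdorff formula, $\log\mathsf w$ has linear part $U+U'$. Modulo $\fu^+_\C+\fu^-_\C$, its quadratic part is
\[\sum_{j\leq k_0}\mathsf z_j(X_jX_j')+[U,v_k]-\tfrac12[U,U'].\]

Give the coordinates of $U$ and $U'$ weight $3/2$. Number rows and columns from $0$. In each pair $(X,X')=(X_j,X'_j)$, give $X_{il}$ weight $1+\vartheta(l^2-2il)$ and $X'_{li'}$ weight $1-2\vartheta i'l$, where $\vartheta>0$ is very small. The monomial $X_{il}X'_{li'}$ has weight $2+\vartheta\big((l-i-i')^2-(i+i')^2\big)$. As $q\geq d+d'-1$, the initial form of the entry $(XX')_{ii'}$ is $X_{i,i+i'}X'_{i+i',i'}$. These monomials are squarefree and pairwise coprime. Perturb the weights slightly so that the monomials have distinct weights.

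Let $\mathfrak q$ be the span of the images of the $\mathsf z_j$ in $\fg_\C/(\fu_\C^++\fu^-_\C+\fm_\C)$. Choose linear forms on this quotient which restrict to a basis of $\mathfrak q^*$. Applied to $\sum_j\mathsf z_j(X_jX_j')$, they give linearly independent combinations of the entries of the $X_jX'_j$. By Gaussian elimination, we may assume that the initial forms of these combinations are distinct monomials among those above. They have weight close to $2$. The cubic terms, and the quadratic terms containing $U$, have larger weight. Add to these linear forms the coordinates along $\fu^\pm_\C$, whose initial forms on $\Phi$ are the coordinates of $U$ and $U'$.

We have found $d_0\geq\dim G/M-k_0$ linear forms in $\Phi$ whose product $P$, restricted to the subspace, has a squarefree monomial as initial form. Thus $\lct(P)\geq1$. Since $|P|\ll\|\Phi\|^{d_0}$, the function $\|\Phi\|^{-2x}$ is integrable near $0$ in the complex variables for every $x<d_0$.

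We pass to the real variables as in \cite[\S2.3]{Sa}. The compact linear group $M$ is a smooth real algebraic set, and $\mathsf w$ is a polynomial map. Composing generators of the ideal of $M$ with $\mathsf w$ gives a real polynomial map whose norm is $\asymp\|\Phi\|$ in a complex neighbourhood of $0$. Take a log resolution, defined over $\R$, of the ideal of its components. Let $a_i$ and $b_i$ be the orders of the Jacobian and of the ideal along the divisors that meet the fibre over $0$. Complex integrability of $\|\Phi\|^{-2x}$ means that $xb_i<a_i+1$ for all $i$. By the same change of variables, these inequalities imply real integrability of $\|\Phi\|^{-x}$ near $0$. Finally $\mathsf w\in B_tM$ implies $\|\Phi\|\ll t$, and Chebyshev's inequality with $x=d_0-1$ gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}

\paragraph{The upper bound}
Let $p:=2k$ and $k_1:=6k+2$. For $Y\in\fa^+$ take
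\[s:=\frac1{k_1}\min_{\alpha\in\Theta}\alpha(Y),\qquad\cO:=\{\beta\}.\]
Let $\phi_\pm$ be the image under $\exp$ of the uniform measure on a fixed, sufficiently small ball of $\fu^\pm$. The pair is admissible because $k_1\geq p$.

Put $q_0:=\theta_\eps*\phi_-*\lambda_0*\phi_+$, $\check q_0(g):=q_0(g^{-1})$ and $\Upsilon:=(q_0*\check q_0)^{*k}$. The function $\Upsilon$ is positive definite and supported in a fixed compact set, so $S_0^p=\tr\pi(\Upsilon)\ll\Upsilon(e)$. In the convolution defining $\Upsilon$, all factors $\lambda_0$ can be moved to the right, by $M$-invariance. Bound the first factor $\theta_\eps$ by $O(\eps^{-\dim G})\mathbf 1_{B_\eps}$, and move the other factors of size $\eps$ to the left by bounded conjugations. What remains is the word $\mathsf w$, in independent variables with bounded densities and small supports, followed by a uniform element $m\in M$. By Lemma \ref{lem:smallball},
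\[S_0^p\ll\eps^{-\dim G}\,\mathbb P(\mathsf wm\in B_{C\eps})\ll\eps^{-\dim G/M}\,\mathbb P(\mathsf w\in B_{C\eps}M)\ll\eps^{-k}.\]
The same bound holds when $\phi_+$ is conjugated by an element of $A_1$. By the triangle inequality it therefore holds for $S_1^p$. As $\beta\in\Theta$, formula \eqref{eq:E} gives
\[\cE\ll(1+\|Y\|)^Ce^{3ks-\beta(Y)/2}\leq(1+\|Y\|)^Ce^{-s}.\]
By Proposition \ref{prop:local}, the estimate \eqref{eq:local} holds with this $s$. Summing over the cells of the ball,
\[|\mu_T(f)-V(T)m_\Gamma(f)|\ll T^C\max_{\alpha\in\Theta}e^{\|2\rho-\alpha/k_1\|T}\,|f|_{Lip}.\]
By \eqref{eq:rho}, $\|2\rho-\alpha/k_1\|^2\leq\delta_0^2-2\langle\rho,\alpha\rangle/k_1$. Also $\langle\rho,\beta\rangle\dim N\geq\langle\rho,2\rho\rangle=\delta_0^2/2$. Hence for $\alpha\in\Theta$,
\[\Big\|2\rho-\frac\alpha{k_1}\Big\|\leq\delta_0-\frac{\langle\rho,\alpha\rangle}{k_1\delta_0}\leq\delta_0-\frac{\delta_0}{200\,k_1\dim N}.\]
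Since $V(T)\gg e^{\delta_0T}$, part (i) holds with $c=1/(201\,k_1)$.

\paragraph{The lower bound}
Let $\mathcal T$ be the support of $\mu_T$, a finite union of tori. For small $t$, the $t$-neighbourhood of a torus $F$ lifts into the product of the corresponding $AM$-orbit with the exponential of a ball of radius $O(t)$ in $\fn\oplus\fn^-$. So it has measure $\ll t^{2\dim N}\vol_\fa(F)$, and the $t$-neighbourhood of $\mathcal T$ has measure $\ll t^{2\dim N}\mu_T(1)$. Choose $t\asymp\mu_T(1)^{-1/(2\dim N)}$ so that this measure is at most $\frac12$.

The function $f:=\min(t,d(\cdot,\mathcal T))$ satisfies $|f|_{Lip}\leq2$, $\mu_T(f)=0$ and $m_\Gamma(f)\geq t/2$. An estimate as in (i), with any normalisation, therefore forces $t\ll e^{-uT}$. By (i) we have $\mu_T(1)\ll T^re^{\delta_0T}$, and so $u\leq\delta_0/(2\dim N)$. \qed

\end{document}
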